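\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,fullpage,enumitem,hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\renewcommand{\H}{\mathbb{H}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\Hd}{\mathcal{H}}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\phi}{\varphi}
\renewcommand{\hat}{\widehat}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\exc}{exc}
\DeclareMathOperator{\mass}{mass}
\DeclareMathOperator{\cost}{cost}
\setlist[enumerate]{label=(\arabic*)}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\begin{document}

\title{Optimal exponents for traveling salesman in Carnot groups}
\author{Claude}
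\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 28A75, 53C17}
\keywords{Carnot group, Heisenberg group, Traveling Salesman Theorem, Jones $\beta$-numbers}

\begin{abstract}
We characterize the powers of Jones's $\beta$-numbers whose summability is necessary, and those whose summability is sufficient, for a subset of a Carnot group to lie on a rectifiable curve. The necessary powers are those at least twice the Engel length of the horizontal layer, a number that can be smaller than the step. The sufficient powers are described by a renorming property of the horizontal layer. It follows that the ordinary $\beta$-numbers give a two-sided traveling salesman theorem in all Carnot groups of rank two and in all free Carnot groups. In the first Heisenberg group the exponent is 4, which answers a question of Li and Schul. We also strengthen both directions of Li's theorem on stratified $\beta$-numbers.
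\end{abstract}

\maketitle

\section{Introduction}

Which subsets of a metric space can be covered by a curve of finite length? Jones \cite{Jones} answered this in the plane by measuring how far the set is from a line in each ball and summing the squares of these measurements. Okikiolu \cite{Ok} extended his theorem to $\R^n$, and Schul \cite{Schul} to Hilbert space.

We study the question in a Carnot group $G$ of step $s$ and Hausdorff dimension $Q$, with Carnot--Carath\'eodory metric $d$ and horizontal layer $V_1$. We assume that the rank $\dim V_1$ is at least 2. For $E\subset G$, let $\ell(E)$ be the infimum of the lengths of curves containing $E$, and let
\[
\beta_E(x,r):=\inf_L\sup_{z\in E\cap B(x,r)}\frac{d(z,L)}{r},
\]
where $L$ runs over horizontal lines. For a nonnegative function $F$ of balls, write
\[
\cI(F):=\int_0^\infty\int_G F(x,r)\,dx\,\frac{dr}{r^Q}.
\]
We call $p>0$ \emph{necessary} if $\ell(E)<\infty$ implies $\cI(\beta_E^p)<\infty$. We call it \emph{sufficient} if $\diam E+\cI(\beta_E^p)<\infty$ implies $\ell(E)<\infty$. In $\R^n$ the exponent 2 is both.

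In the first Heisenberg group $\H$, Ferrari, Franchi and Pajot \cite{FFP} showed that 2 is sufficient, and Juillet \cite{Juillet} showed that it is not necessary. Li and Schul proved that 4 is necessary \cite{LS1} and that every $p<4$ is sufficient \cite{LS2}. They asked whether 4 is sufficient, and this is recorded as open in \cite{Li} and \cite{FV}. For general $G$, Chousionis, Li and Zimmerman \cite{CLZ} showed that $2s^2$ is necessary.

Li \cite{Li} observed that no exponent is both necessary and sufficient in $\R^2\times\H$, and he introduced the stratified $\beta$-numbers to close the gap. With $\pi_i$ the projection of $G$ onto its quotient of step $i$, these are given by
\[
\hat\beta_E(x,r)^{2s}:=\inf_L\sum_{i=1}^s\sup_{z\in E\cap B(x,r)}\left(\frac{d(\pi_i(z),\pi_i(L))}{r}\right)^{2i}.
\]

\begin{theorem}[\cite{Li}]\label{th:li}
For every $E\subset G$, $\ell(E)\approx\diam E+\cI(\hat\beta_E^{2s})$.
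\end{theorem}

In particular, $2s$ is always necessary and 2 is always sufficient. Theorem \ref{th:li} was extended to measures in \cite{BLZ}. It leaves open which groups actually need the stratification.

Our first result improves both directions of Theorem \ref{th:li}. Define the \emph{Engel length} of $G$ by
\[
e:=\min\{k\ge1:\ad_v^kw=0\text{ for all }v,w\in V_1\}.
\]
Then $e\le s$, and the inequality can be strict (see Section \ref{s:compute}). Set
\begin{align*}
\sigma_E(x,r)&:=\inf_L\sum_{i=1}^s\sup_{z\in E\cap B(x,r)}\left(\frac{d(\pi_i(z),\pi_i(L))}{r}\right)^{2\min\{i,e\}},\\
\alpha_E(x,r)&:=\inf_{l}\sup_{z\in E\cap B(x,r)}\frac{\dist(\pi_1(z),l)}{r},
\end{align*}
where $l$ runs over affine lines in $V_1$.

\begin{theorem}\label{th:strat}
There are $\epsilon_0,C>0$ depending only on $(G,d)$ so that for every $E\subset G$,
\begin{enumerate}
\item $\diam E+\cI(\sigma_E)\le C\ell(E)$,
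\item $\ell(E)\le C\big(\diam E+\cI(\alpha_E^2)+\cI(\mathbf 1_{\{\beta_E>\epsilon_0\}})\big)$.
\end{enumerate}
\end{theorem}

As $\alpha_E^2+\mathbf 1_{\{\beta_E>\epsilon_0\}}\lesssim\hat\beta_E^{2s}\lesssim\sigma_E$, this contains Theorem \ref{th:li}. Part (1) lowers the exponents on all layers above $e$. Part (2) says that a square function is needed only on the first layer; for the others it is enough to count the balls that fail to be flat at one fixed threshold. Conditions of this form were introduced for Ahlfors regular sets in Heisenberg groups by F\"assler, Pinamonti and Zambanini \cite{FPZ}. See also Chen, F\"assler and Zambanini \cite{CFZ}, who bound the stratified numbers of intrinsic Lipschitz graphs in Heisenberg groups by first-layer data.

We now return to the ordinary $\beta$-numbers. Viewing vectors of $V_1$ as points of $G$, define the angle between nonzero $u,u'\in V_1$ to be
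\[
\angle(u,u'):=d\big(u/|u|,\,u'/|u'|\big).
\]
In $\H$ this behaves like the square root of the Euclidean angle. A \emph{gauge} is a positively 1-homogeneous function $U$ on $V_1$ with $|u|\le U(u)\le\Lambda|u|$ for some $\Lambda$. It need not be convex or continuous. We say that $G$ is \emph{$p$-smooth} if there are a gauge $U$ and a constant $C$ with
\begin{equation}\label{e:smooth}
U(u)+U(u')-U(u+u')\le C(|u|+|u'|)\,\angle(u,u')^p,\qquad\forall u,u'\in V_1\setminus\{0\}.
\end{equation}
Our main theorem is the following.

\begin{theorem}\label{th:main}
Let $G$ be a Carnot group and $p>0$.
\begin{enumerate}
\item $p$ is necessary if and only if $p\ge 2e$. In this case $\cI(\beta_E^p)\lesssim\ell(E)$ for all $E$.
\item $p$ is sufficient if and only if $G$ is $p$-smooth. In this case $\ell(E)\lesssim\diam E+\cI(\beta_E^p)$ for all $E$.
\end{enumerate}
\end{theorem}

Condition \eqref{e:smooth} is a finite dimensional inequality, and it can often be decided from the Lie brackets.

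\begin{proposition}\label{p:compute}
Let $k\ge1$ be an integer.
\begin{enumerate}
\item If only finitely many unit vectors $v\in V_1$ admit a nonzero $w\in V_1$ with $w\perp v$ and $\ad_v^{k-1}w=0$, then $G$ is $2k$-smooth.
\item Suppose $P\subset V_1$ is a nonzero subspace in which every unit $v$ admits a nonzero $w\in P$ with $w\perp v$ and $\ad_v^kw=0$. Then $G$ is not $p$-smooth for any $p>2k$.
\item If $p>4e/3$ and $k=\lceil p/2\rceil$, then $G$ is $p$-smooth if and only if there is a gauge $V$, smooth away from $0$, such that
\begin{equation}\label{e:hess}
D^2V(v)[w,w]\le0\qquad\text{whenever }v\ne0\text{ and }\ad_v^{k-1}w=0.
\end{equation}
\end{enumerate}
\end{proposition}

\begin{corollary}\label{c:sharp}
Some exponent is both necessary and sufficient in $G$ if and only if \eqref{e:hess} has a solution for $k=e$. The exponent is then $2e$, and
\[
\ell(E)\approx\diam E+\cI(\beta_E^{2e}),\qquad\forall E\subset G.
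\]
This is the case for every group of rank two and for every free Carnot group. In particular, it holds with exponent $4$ in $\H$ and with exponent $6$ in the Engel group. A group of step two has such an exponent exactly when no two independent horizontal vectors commute. In any group of step at most three, the set of sufficient exponents is $(0,2]$, $(0,4]$ or $(0,6]$.
\end{corollary}

We do not have a closed formula for the supremum of the sufficient exponents in an arbitrary group. Nor do we know whether it is always attained, or always an even integer.

The usual route to these theorems compares the triangle inequality excess of three points with a power of $\beta$. In $\H$, an upper bound for the excess by a power above 2 is false \cite{LS2}. We instead use $\beta$-numbers \emph{pinned} at a point of $E$, meaning that the line must pass through that point. These do control the excess, and we show that the nets of $E$ can be chosen so that pinned and ordinary numbers have the same sums, up to a small multiple of $\ell(E)$ (Proposition \ref{p:nets}). The ideas of passing to smaller balls and of letting gaps in $E$ pay for errors come from \cite{LS2}. For necessity, we control all layers at once by the $3/2$-variation of the projected curve, using Young's inequality as in rough path theory \cite{FVic}. The division into flat and non-flat balls follows \cite{Ok,Schul}.

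Theorem \ref{th:main}(2) has a precedent in Banach spaces, where Badger and McCurdy \cite{BM} obtain sufficient exponents from the modulus of smoothness. Our construction of a gauge as a supremum over trees is modeled on Pisier's renorming theorem \cite{Pisier}. The proofs below do not use any earlier traveling salesman theorem.

\section{Preliminaries}

We identify $G$ with its stratified Lie algebra $\g=V_1\oplus\dots\oplus V_s$ through the exponential map. The group product is written $g\cdot h$, and $g_j$ is the component of $g$ in $V_j$. Fix a Euclidean norm $|\cdot|$ making the layers orthogonal. The dilations $(\delta_\lambda g)_j=\lambda^jg_j$ are automorphisms that scale $d$ by $|\lambda|$, also for $\lambda<0$, and
\[
\|g\|:=d(0,g)\approx\max_j|g_j|^{1/j}.
\]
Balls are closed and have Haar measure $cr^Q$, so $G$ is doubling. Each quotient $\pi_i(G)$ carries its own Carnot--Carath\'eodory metric, for which $\pi_i$ is a 1-Lipschitz homomorphism. We write $\pi=\pi_1$ and $\pi x=\pi(x)$. Homogeneous metrics are all biLipschitz equivalent, so the choice of $d$ affects only constants.

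A horizontal line is a set $\{g\cdot tv:t\in\R\}$ with $v\in V_1$ a unit vector; it is isometric to $\R$. A Lipschitz curve $\gamma$ in $(G,d)$ satisfies $\gamma^{-1}\gamma'=(\pi\gamma)'$ almost everywhere and has the same length as $\pi\gamma$. We will use the standard identities
\begin{equation}\label{e:ident}
(-tv)\cdot g\cdot(tv)=\exp(-t\ad_v)g,\qquad h'=\phi(\ad_h)(h^{-1}h'),\quad\text{where }\phi(z)=\frac{z}{1-\exp(-z)}.
\end{equation}
Here $h'$ is the derivative of a path $h$ in exponential coordinates and $h^{-1}h'$ is its left logarithmic derivative.

Implicit constants depend on $(G,d)$, on $p$, on the gauge when one is fixed, and on any subscripts. We write $r_k=2^{-k}$.

The functions $\alpha_E$, $\beta_E$ and $\sigma_E$ increase with $E$ and vanish when the ball misses $E$. We have $\alpha_E\le\beta_E\le1$ and $\beta_E^{2e}\le\sigma_E\le s$. If $B(x,r)\subset B(x',r')$ and $r'\approx r$, then the value of each function at $(x,r)$ is at most a constant times its value at $(x',r')$. Consequently, if the sets $X_k\subset E$ are $r_k/4$-separated and $R\ge1$, then
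\begin{equation}\label{e:disc1}
\sum_k\sum_{x\in X_k}r_kF(x,Rr_k)\lesssim_R\cI(F),\qquad F\in\{\alpha_E^2,\beta_E^p\}.
\end{equation}
If each $X_k$ is a maximal $r_k$-separated subset of $E$, then
\begin{equation}\label{e:disc2}
\cI(\sigma_E)\lesssim\sum_{k\in\Z}\sum_{x\in X_k}r_k\sigma_E(x,2r_k).
\end{equation}
For fixed $x$, the function $r\beta_E(x,r)$ is nondecreasing in $r$. At its points of continuity, which are all but countably many, $\beta_{E_N}(x,r)\to\beta_E(x,r)$ whenever $E_N\to E$ in Hausdorff distance. Similar remarks apply to $\alpha$ and $\sigma$. In particular, no integral changes when $E$ is replaced by its closure, for which the integrands are Borel.

Finally, for a vector valued function $f$ on an interval $I$, let
\[
[f]=[f]_I:=\sup\Big(\sum_i|f(t_{i+1})-f(t_i)|^{3/2}\Big)^{2/3},
\]
the supremum being over increasing sequences in $I$. This is a seminorm, bounded by the total variation. Young's inequality (\cite{Young}, \cite[Chapter 6]{FVic}) states that for Lipschitz functions $f,g:[a,b]\to\R$,
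\begin{equation}\label{e:young}
\Big[\int_a^{\,\cdot}f\,dg\Big]\lesssim(|f(a)|+[f])\,[g].
\end{equation}

\section{Lemmas}

The first lemma bounds the drift of a curve from a horizontal segment in terms of its projection.

\begin{lemma}\label{l:drift}
Let $\gamma:[a,b]\to G$ be Lipschitz and write $\pi\gamma(t)-\pi\gamma(a)=\tau(t)v+y(t)$. Here $v\in V_1$, $|v|\le M$, and $\tau:[a,b]\to[0,1]$ is Lipschitz and nondecreasing with $\tau(a)=0$. Put $L(t)=\gamma(a)\cdot\tau(t)v$.
\begin{enumerate}
\item If $[\ad_v^ky]\le\kappa\lambda^{k+1}$ for all $k\ge0$, where $\kappa\le M$ and $\lambda>0$, then $d(\gamma(t),L(t))\lesssim_M\lambda\kappa^{1/s}$.
\item If $[y]\le M$, then $d(\pi_i\gamma(t),\pi_iL(t))\lesssim_M[y]^{1/\min\{i,e\}}$ for every $i$.
\item The image of $\gamma$ has diameter $\lesssim[\pi\gamma]$.
\end{enumerate}
\end{lemma}

\begin{proof}
Assume $\gamma(a)=0$ and fix $t$. For $\xi\in[a,t]$, let
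\[
h(\xi)=(-\tau(t)v)\cdot\gamma(\xi)\cdot\big((\tau(t)-\tau(\xi))v\big).
\]
Then $h(a)=0$, $\|h(t)\|=d(\gamma(t),L(t))$, and
\[
h^{-1}h'(\xi)=\sum_{k<s}\frac{(\tau(\xi)-\tau(t))^k}{k!}\ad_v^ky'(\xi).
\]
The $k$th term lies in $V_{k+1}$. So if $H=\delta_{1/\lambda}h$ and $X=H^{-1}H'$, then \eqref{e:young} shows that the primitive of $X$ has $3/2$-variation $\lesssim\kappa$. By \eqref{e:ident}, $H_j'$ is linear in $X$, with coefficients that are polynomials in $H_1,\dots,H_{j-1}$. Induction on $j$ and \eqref{e:young} give $[H_j]\lesssim_M\kappa$. Hence $\|H(t)\|\lesssim_M\kappa^{1/s}$, which is (1).

For (2), let $m=\min\{i,e\}$. In $\pi_i(G)$ we have $\ad_v^ky=0$ for $k\ge m$, so (1) applies there with $\lambda=[y]^{1/m}$ and $\kappa\approx_M1$. For (3), apply (1) with $v=0$, $\lambda=[\pi\gamma]$ and $\kappa=1$.
\end{proof}

The next lemma goes in the opposite direction. Two horizontal lines can stay close only if their offset is much smaller than their distance suggests.

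\begin{lemma}\label{l:poly}
Let $v,w\in V_1$ with $|v|=1$, let $g\in G$, and put $h(t)=(-tv)\cdot g\cdot(t(v+w))$. Suppose that $\|h(t)\|\le\lambda$ at $s+1$ points of $[-M,M]$ that are $1/M$-separated. Then for all $j\ge1$ and $k\ge0$,
\[
|\ad_v^kg_j|\lesssim_M\lambda^{j+k},\qquad|\ad_v^kw|\lesssim_M\lambda^{k+1}.
\]
\end{lemma}

\begin{proof}
We have $h^{-1}h'=w+(1-\exp(-\ad_h))v$, so \eqref{e:ident} gives $h'=\phi(\ad_h)w-\ad_vh$. With $H=\delta_{1/\lambda}h$, $b=w/\lambda$ and $D=\lambda^{-1}\ad_v$, this becomes
\begin{equation}\label{e:ode}
DH=\phi(\ad_H)b-H'.
\end{equation}
The polynomial $H$ has degree at most $s$, so its coefficients are bounded by interpolation. Suppose $H,DH,\dots,D^kH$ have bounded coefficients. For $i\le k$, the vector $D^ib$ is the derivative of the $V_{i+1}$ component of $D^iH$, so it is bounded. Since $D$ is a derivation, applying $D^k$ to \eqref{e:ode} shows that $D^{k+1}H$ has bounded coefficients. Thus all the vectors $D^kH(0)$ and $D^kb$ are bounded, which is the claim.
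\end{proof}

We deduce an algebraic description of the angle. Note that $\angle$ satisfies the triangle inequality, is at most 2, and is at least the Euclidean distance between the two unit vectors.

\begin{lemma}\label{l:angle}
Let $v\in V_1$ be a unit vector.
\begin{enumerate}
\item If $|\ad_v^kw|\le\lambda^{k+1}$ for all $k\ge0$ and $v+w\neq0$, then $\angle(v,v+w)\lesssim\lambda$.
\item If $v'$ is a unit vector, then $|\ad_v^k(v'-v)|\lesssim\angle(v,v')^{k+1}$ for all $k\ge0$.
\item If $\angle(v,u_i)\le\lambda$ for all $i$ and $\sum u_i\ne0$, then $\angle(v,\sum u_i)\lesssim\lambda$.
\end{enumerate}
\end{lemma}

\begin{proof}
Lemma \ref{l:drift}(1), applied to $\gamma(t)=t(v+w)$, gives $d(v,v+w)\lesssim\lambda$. Normalizing $v+w$ moves it by at most $|w|\le\lambda$, so (1) holds. As $d(tv,tv')=t\angle(v,v')$ for $t\in[0,1]$, part (2) is Lemma \ref{l:poly} with $g=0$. Finally, $\sum u_i$ is a positive multiple of $v+w$, where $w$ is a convex combination of the vectors $u_i/|u_i|-v$. So (3) follows from (2) and (1).
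\end{proof}

\begin{lemma}\label{l:lines}
Let $F\subset G$ consist of $s+1$ points with mutual distances in $[r/M,Mr]$. Suppose each point of $F$ is within $\lambda r$ of both of the horizontal lines $L$ and $L'$, and let $v$ be a unit direction of $L$. Then $L'$ has a direction $v'$ with $\angle(v,v')\lesssim_M\lambda$. Moreover, each $z\in L'$ with $d(z,F)\le Mr$ can be written as $z=q\cdot g$ with $q\in L$ and
\[
|\ad_v^kg_j|\lesssim_M\lambda^{j+k}r^j,\qquad\forall j\ge1,\ k\ge0.
\]
\end{lemma}

\begin{proof}
Dilate so that $r=1$. If $\lambda\gtrsim_M1$, it is enough to let $q$ be a point of $L$ nearest to $z$. So suppose $\lambda$ is small. The line $\pi(L')$ passes within $2\lambda$ of two well separated points of $\pi(L)$, so $L'$ has a direction $v+w$ with $w\perp v$ and $|w|\lesssim_M\lambda$. Choose $q\in L$ with $\pi z-\pi q\perp v$, and parameterize the lines by $L(t)=q\cdot tv$ and $L'(t)=z\cdot t(v+w)$.

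Each point of $F$ yields bounded $t,t'$ with $d(L(t),L'(t'))\le2\lambda$. Projecting onto $\R v$ gives $|t-t'|\le2\lambda$, and so $d(L(t),L'(t))\lesssim\lambda$. The resulting $s+1$ values of $t$ are $1/(2M)$-separated. Now apply Lemmas \ref{l:poly} and \ref{l:angle}(1).
\end{proof}

\section{The limitations of $\beta$}

In this section we prove the two ``only if'' statements of Theorem \ref{th:main}. Both come from one snowflake construction, in the spirit of \cite{Juillet} and \cite{BM}.

A \emph{splitting tree} $T$ is a finite binary tree with a nonzero vector of $V_1$ at each node, such that each interior vector $u$ is the sum of its two children $u_0,u_1$, and these make a Euclidean angle of at most $\pi/3$. It is \emph{balanced} if $|u_0|=|u_1|$ at every interior node. Define
\[
\mass(T)=\sum_{\text{leaves}}|u|,\qquad\cost(T)=\sum_{\text{interior nodes}}|u|\,\angle(u_0,u_1)^p.
\]

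\begin{lemma}\label{l:tree}
Let $p>1$ and $\eta>0$, and let $T$ be a splitting tree with root $u$. There is a compact set $E$ with
\[
\diam E\le|u|+\eta,\qquad|\ell(E)-\mass(T)|\le\eta,\qquad\cI(\beta_E^p)\lesssim\cost(T)+\eta.
\]
If $T$ is balanced, we can also arrange that $\cI(\beta_E^p)+\eta\gtrsim\cost(T)$.
\end{lemma}

\begin{proof}
We first describe a single operation. Let $E$ be a finite union of disjoint compact horizontal segments, and let $S$ be one of them. Suppose $S$ has displacement $u=u_0+u_1$, with $u_0,u_1$ as above, and put $\lambda=\angle(u_0,u_1)$. Let $Z_N$ be the horizontal polygon that starts at the initial point of $S$ and has $2N$ edges, with displacements $u_0/N$ and $u_1/N$ in turn. Let $E_N$ be $E$ with $S$ replaced by $Z_N$. We claim that $Z_N\to S$ uniformly and that
\begin{equation}\label{e:zig}
\cI(\beta_{E_N}^p)=\cI(\beta_E^p)+\Theta_N+o(1),\qquad0\le\Theta_N\lesssim|u|\lambda^p,
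\end{equation}
with $\Theta_N\gtrsim|u|\lambda^p$ for large $N$ if $|u_0|=|u_1|$.

Dilate so that $|u|=1$, and parameterize $Z_N$ by $[0,1]$ with constant speed. Its projected displacement at time $t$ is $tu+f(t)w$, where $w=u_0/|u_0|-u_1/|u_1|$ and $f$ is 2-Lipschitz with period $1/N$. Lemma \ref{l:angle} gives $|\ad_u^kw|\lesssim\lambda^{k+1}$. On an interval of length $r$, the function $f$ has total variation $\lesssim r$ and oscillation $\lesssim1/N$, so $[f]\lesssim r\min\{1,(Nr)^{-1/3}\}$. We dilate by $1/r$ and apply Lemma \ref{l:drift}(1). This shows that the corresponding piece of $Z_N$ is within
\[
C\lambda r\min\{1,(Nr)^{-1/(3s)}\}
\]
of a horizontal segment with the same initial point. Taking $r=1$ shows that $Z_N\to S$.

Fix $\bar r<1/4$ much smaller than the distances between the segments of $E$. The part of $\cI(\beta_{E_N}^p)$ with $r\ge\bar r$ converges to $\cI(\beta_E^p)$ by dominated convergence; here we use $p>1$. For large $N$, the remaining part is
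\[
\Theta_N=\int_0^{\bar r}\int_G\beta_{Z_N}(x,r)^p\,dx\,\frac{dr}{r^Q}.
\]
The function $\langle\pi Z_N(t),u\rangle$ increases at rate at least $1/2$, so a ball of radius $r$ meets $Z_N$ only during a time interval of length $4r$. Also, $\beta_{Z_N}(x,r)=0$ unless $x$ is within $r$ of $Z_N$ and within $Cr$ of a corner. The set of such $x$ has measure $\lesssim\min\{r^{Q-1},Nr^Q\}$. Therefore
\[
\Theta_N\lesssim\lambda^p\int_0^{1/N}N\,dr+\lambda^p\int_{1/N}^1(Nr)^{-p/(3s)}\,\frac{dr}{r}\lesssim\lambda^p.
\]

Now suppose $|u_0|=|u_1|$. For a small constant $c$, the balls of radius $c/N$ around the $2N-1$ corners are disjoint. If $x$ lies in one of them and $2c/N\le r\le3c/N$, then $B(x,r)$ contains a piece of length $c/N$ of both adjacent edges. Lemma \ref{l:lines} shows that both edges make an angle $\lesssim\beta_{Z_N}(x,r)$ with an optimal line. Hence $\beta_{Z_N}(x,r)\gtrsim\lambda$. Integrating gives $\Theta_N\gtrsim\lambda^p$ and proves the claim.

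Finish the operation by deleting tiny neighborhoods of the corners of $Z_N$, so that we again have disjoint segments. This does not increase $\cI(\beta^p)$, and by Fatou's lemma it decreases it as little as we like. A curve that runs along the old segments can be rerouted along $Z_N$, at the price of one extra arc of length $o(1)$ joining the endpoints of $Z_N$ and $S$.

To prove the lemma, start with one segment whose displacement is the root of $T$, and go down the tree. At each node, apply the operation in turn to every segment that came from this node. The displacements of those segments are positive multiples of the vector at the node, and they sum to it up to the deleted pieces. There are finitely many operations, so we can make the total error as small as we like. The final set has $\Hd^1(E)$ close to $\mass(T)$ and lies on a curve of nearly that length. Summing \eqref{e:zig} gives the bounds on $\cI(\beta_E^p)$.
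\end{proof}

\begin{proposition}\label{p:notnec}
No $p<2e$ is necessary.
\end{proposition}

\begin{proof}
As $\beta\le1$, we may assume $p>1$. Choose orthonormal $v,w\in V_1$ with $\ad_v^{e-1}w\ne0$, and let $v_\omega=v\cos\omega+w\sin\omega$. By continuity and Lemma \ref{l:angle}(2), there is $\omega_0>0$ such that $\angle(v_{\omega-\theta},v_{\omega+\theta})\gtrsim\theta^{1/e}$ for $|\omega|\le\omega_0$ and small $\theta>0$.

Starting from $v$, split each vector of direction $v_\omega$ into two vectors of equal length with directions $v_{\omega\pm\theta}$. Continue to depth $n=\lfloor\omega_0^2/(2\theta^2)\rfloor$. The resulting balanced tree has mass $(\cos\theta)^{-n}\lesssim1$. By Chebyshev's inequality, at least half of the nodes at each depth have $|\omega|\le\omega_0$. So the cost is $\gtrsim\theta^{p/e-2}$, which is unbounded as $\theta\to0$.

Lemma \ref{l:tree} and dilation now give sets $E_j\ni0$ with $\ell(E_j)\le2^{-j}$ and $\cI(\beta_{E_j}^p)\ge j$. Their union lies on a rectifiable curve and has infinite integral.
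\end{proof}

\begin{proposition}\label{p:gauge}
If $p$ is sufficient, then $G$ is $p$-smooth.
\end{proposition}

\begin{proof}
For $p\le2$ the gauge $|\cdot|$ satisfies \eqref{e:smooth}, so let $p>2$. We first show that there is $C_0$ with
\begin{equation}\label{e:unif}
\ell(E)\le C_0\big(\diam E+\cI(\beta_E^p)\big),\qquad\forall E\subset G.
\end{equation}
Suppose not, and fix a unit $v\in V_1$. After dilating and translating, we have sets $E_j\ni2^{-j}v$ with $\ell(E_j)\ge j$ and $\diam E_j+\cI(\beta_{E_j}^p)=2^{-j}/10$. Let $E=\bigcup_{j\ge1}E_j$. If $B(x,r)$ meets two of the $E_j$, then $\|x\|\lesssim r$. Hence
\[
\cI(\beta_E^p)\le\sum_j\cI(\beta_{E_j}^p)+C\int_0^\infty\min\{1,r^{-p}\}\,dr<\infty.
\]
As $\ell(E)=\infty$, this contradicts the sufficiency of $p$.

By \eqref{e:unif} and Lemma \ref{l:tree}, there is $C_1$ such that $\mass(T)\le C_0|u|+C_1\cost(T)$ for every tree $T$ with root $u$. Put $U(0)=0$ and
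\[
U(u)=\sup\{\mass(T)-C_1\cost(T):T\text{ has root }u\}.
\]
Then $U$ is positively homogeneous, and $|u|\le U(u)\le C_0|u|$. If $u$ and $u'$ make a Euclidean angle of at most $\pi/3$, joining trees for $u$ and $u'$ at a new root gives
\[
U(u+u')\ge U(u)+U(u')-C_1|u+u'|\,\angle(u,u')^p.
\]
Otherwise $\angle(u,u')\ge1$, and \eqref{e:smooth} is immediate.
\end{proof}

\section{Necessity}

We now prove Theorem \ref{th:strat}(1). Since $\beta_E^p\le\sigma_E$ for $p\ge2e$, this and Proposition \ref{p:notnec} give Theorem \ref{th:main}(1).

Let $\gamma:[0,\ell]\to G$ be parameterized by arclength, with image $\Gamma$. We must show that $\cI(\sigma_\Gamma)\lesssim\ell$. Put $c=\pi\gamma$. For an interval $I=[a,b]$, let
\[
c(I)=c(b)-c(a),\qquad W(I)=[c]_I,\qquad D(I)=\inf_\tau\,[c-\tau c(I)]_I,
\]
where $\tau$ runs over nondecreasing Lipschitz maps of $I$ onto $[0,1]$. The quantity $W(I)$ is continuous in the endpoints, positive if $a<b$, and at most $b-a$. When an interval is subdivided, $W$ is subadditive and $W^{3/2}$ is superadditive. We also have
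\begin{equation}\label{e:Dmono}
D(I)\le2D(J),\qquad I\subset J.
\end{equation}
Indeed, let $y=c-\tau c(J)$, and let $\tau'$ be the affine renormalization of $\tau|_I$ onto $[0,1]$. If $\tau$ is constant on $I$, take any admissible $\tau'$. Then on $I$ the function $c-\tau'c(I)$ differs by a constant from $y-\tau'(y(b)-y(a))$, whose seminorm is at most $2[y]_J$.

\subsection{Two filtrations}

We use a version of the one-third trick, with intervals measured by $W$. Put $R_n=10^{-n}W([0,\ell])$. We construct nested finite sets $Z_n\subset[0,\ell]$ whose complementary intervals satisfy $R_n\le W\le2R_n$. Let $Z_0=\{0,\ell\}$. To get $Z_{n+1}$, cut pieces with $W=R_{n+1}$ off the left of each interval of $Z_n$, for as long as the remainder has $W>2R_{n+1}$. Each interval receives at least four new points. Color them alternately red and blue, and give $0$ and $\ell$ both colors.

Any four consecutive points of $Z_n$ include both colors. So the points of either color cut $[0,\ell]$ into intervals with $R_n\le W\le8R_n$. We call these the intervals of generation $n$, and for each color they form a nested sequence of partitions. An interval with $W<R_n$ contains at most one point of $Z_n$, so it lies in a red or blue interval of generation $n$. By superadditivity, an interval has $\lesssim10^{3m/2}$ descendants $m$ generations below it.

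\begin{lemma}\label{l:square}
For either color, $\displaystyle\sum_n\sum_{J\text{ of generation }n}\frac{D(J)^2}{R_n}\lesssim\ell$.
\end{lemma}

\begin{proof}
If $K$ has children $K_1,\dots,K_q$, in order, put
\[
S_K=\sum_i|c(K_i)|,\qquad\Delta(K)=S_K-|c(K)|,\qquad\theta_i=|c(K_i)|/S_K.
\]
If $S_K=0$, take $\theta_i=1/q$. The sum $\sum_K\Delta(K)$ telescopes and is at most $\ell$. By Cauchy--Schwarz,
\begin{equation}\label{e:tent}
\sum_i|c(K_i)-\theta_ic(K)|\le\big(S_K^2-|c(K)|^2\big)^{1/2}\le\big(2S_K\Delta(K)\big)^{1/2}.
\end{equation}

Fix $J$ of generation $n$ and a large $N$, and let $\mathcal D_m$ be the set of descendants of $J$ in generation $n+m$. For $K\in\mathcal D_N$, let $\tau_K$ be the increasing affine map of $K$ onto $[0,1]$. Going up the tree, let $\tau_K=\theta_1+\dots+\theta_{i-1}+\theta_i\tau_{K_i}$ on $K_i$. Define $c_m$ on $J$ by
\[
c_m=c(\min K)+\tau_K\,c(K)\qquad\text{on each }K\in\mathcal D_m.
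\]
The function $c_{m+1}-c_m$ vanishes at the endpoints of each $K\in\mathcal D_m$. Its total variation on $K$ is the left side of \eqref{e:tent}, and $S_K\lesssim R_{n+m}$. If a function $f$ vanishes at the endpoints of the intervals $K$ of a partition, then $[f]^{3/2}\lesssim\sum_K[f]_K^{3/2}$. Together with H\"older's inequality, this gives
\[
[c_{m+1}-c_m]_J\lesssim(\#\mathcal D_m)^{1/6}\Big(R_{n+m}\sum_{K\in\mathcal D_m}\Delta(K)\Big)^{1/2}\lesssim10^{-m/4}\Big(R_n\sum_{K\in\mathcal D_m}\Delta(K)\Big)^{1/2}.
\]
Likewise $[c-c_N]_J^{3/2}\lesssim\sum_{K\in\mathcal D_N}|K|^{3/2}$. This tends to 0 as $N\to\infty$, because $\max W(K)\to0$ forces $\max|K|\to0$ by compactness. As $D(J)\le[c-c_0]_J$, summing in $m$ and applying Cauchy--Schwarz gives
\[
\frac{D(J)^2}{R_n}\lesssim\sum_{m\ge0}10^{-m/4}\sum_{K\in\mathcal D_m}\Delta(K).
\]
Now sum over $J$.
\end{proof}

\subsection{Non-flat balls}

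Let $X_k$ be a maximal $r_k$-separated subset of $\Gamma$. We bound the sum in \eqref{e:disc2}. When $r_k\ge\ell$ there are boundedly many $x\in X_k$, and $\sigma_\Gamma(x,2r_k)\lesssim(\ell/r_k)^2$. These scales contribute $\lesssim\ell$.

Let $r_k<\ell$. For $x\in X_k$, choose $t$ with $\gamma(t)=x$, and choose $I=I_{x,k}=[a,b]\ni t$ with
\[
W([a,t])=W([t,b])=10r_k.
\]
If this is impossible, then $x$ is within $Cr_k$ of an endpoint of $\gamma$, by Lemma \ref{l:drift}(3). There are boundedly many such $x$ for each $k$, and they too contribute $\lesssim\ell$. We discard them.

Put $\kappa(x,k)=D(I_{x,k})/r_k$. Each $I_{x,k}$ lies in a red or blue interval $J$ of a generation $n$ with $R_n\approx r_k$. Since $\diam\gamma(J)\lesssim R_n$, each $J$ is used boundedly many times. So \eqref{e:Dmono} and Lemma \ref{l:square} give
\begin{equation}\label{e:kappa}
\sum_k\sum_{x\in X_k}r_k\,\kappa(x,k)^2\lesssim\ell.
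\end{equation}
This takes care of the balls with $\kappa(x,k)\ge\kappa_0$, where $\kappa_0$ is a small constant to be fixed.

\subsection{Flat balls}

Suppose $\kappa=\kappa(x,k)<\kappa_0$. Write $r=r_k$ and $S=\gamma(I_{x,k})$, and take $\tau$ that nearly attains $D(I)$. Applying the seminorm on each half of $I$ shows that $\tau(t)|c(I)|$ and $(1-\tau(t))|c(I)|$ are both $(10+O(\kappa_0))r$. By Lemma \ref{l:drift}(2), dilated by $r$, the arc $S$ therefore follows a horizontal segment of length about $20r$ whose midpoint is near $x$. Fix $\kappa_0$ so small that
\begin{equation}\label{e:long}
S\subset B(x,11r),\qquad\diam S\ge19r.
\end{equation}
The same lemma gives
\[
\sigma_\Gamma(x,2r)\lesssim\kappa^2+h(x,k)^2,\qquad\text{where }h(x,k)=\sup_{z\in\Gamma\cap B(x,2r)}\frac{d(z,S)}{r}\le2.
\]
Let $n_{k,m}$ be the number of these $x\in X_k$ with $2^{-m}<h(x,k)\le2^{1-m}$. By \eqref{e:kappa}, the proof is finished by multiplying the next estimate by $4^{-m}$ and summing in $m$.

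\begin{lemma}
For every $m\ge0$, $\sum_kr_kn_{k,m}\lesssim2^m(m+1)\ell$.
\end{lemma}

\begin{proof}
Let $H(\delta)$ be the infimum of $\sum\diam A_i$ over covers of $\Gamma$ by sets of diameter at most $\delta$. This function is nonincreasing and at most $\ell$. Fix $k$, and put $r=r_k$ and $\eta=2^{-m}r$. By doubling, we can select $\gtrsim n_{k,m}$ of the points $x$ that are $100r$-separated.

For each selected $x$ there is $z\in\Gamma\cap B(x,2r)$ with $d(z,S)>\eta$. As $\Gamma$ is a curve, it has a subarc $S'\subset B(z,\eta/2)$ with $\diam S'\ge\eta/2$. Then $d(S,S')\ge\eta/2$ and $S'\subset B(x,3r)$. By \eqref{e:long}, $\diam(S\cup S')=\diam S$.

Take a cover of $\Gamma$ by sets of diameter at most $\eta/10$. No set meets both $S$ and $S'$, and both are connected. So the diameters of the sets meeting $S\cup S'$ add up to at least $\diam S+\eta/2$. Replace these sets by their union, which has diameter at most $\diam S+\eta/5\le23r$. Different selected points involve different sets, so
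\[
2^{-m}r_kn_{k,m}\lesssim H(2^{-m}r_k/10)-H(23r_k)\le H(r_{k+m+4})-H(r_{k-5}).
\]
The sum over $k$ of the right side is at most $(m+9)\ell$.
\end{proof}

\section{Sufficiency}

We prove Theorem \ref{th:strat}(2) and the remaining half of Theorem \ref{th:main}(2). For bounded $E$, the Arzel\`a--Ascoli theorem shows that $\ell(E)$ is the supremum of $\ell(F)$ over finite $F\subset E$. So throughout this section \emph{$E$ is finite and $\diam E=1$}. In particular $1\le\ell(E)<\infty$. We drop the subscript $E$.

\subsection{The construction}

Let $U$ be an even gauge with $U\le\Lambda|\cdot|$, and put
\[
A=20(\Lambda+s),\qquad R=10A,\qquad\epsilon=1/(200R).
\]
By a \emph{sequence of nets} we mean sets $Y_0\subset Y_1\subset\dots\subset E$ such that $Y_k$ is $r_k$-separated and every point of $E$ is within $2r_k$ of $Y_k$.

An \emph{edge of level $k$} is a pair of points $x,y\in Y_k$ with $d(x,y)\le Ar_k$ such that no point of $Y_k$ is at distance less than $d(x,y)$ from both. By induction on the distance, any two points of $Y_k$ within $Ar_k$ of each other are joined by a path of edges. A point of $Y_k$ that lies on $j<2$ edges is said to have $2-j$ \emph{free ends}. A point $y\in Y_k$ is \emph{flat} if $\beta(y,Rr_k)<\epsilon$, and an edge is flat if both its endpoints are. Let $T_k$ be the number of free ends of level $k$, and let $N_k$ be the number of non-flat points of $Y_k$.

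If $y\in Y_k$ is flat, choose a line within $\epsilon Rr_k$ of each point of $E\cap B(y,Rr_k)$, and let $t(z)$ be the coordinate of a point of this line nearest to $z$. Then $d(z,z')$ and $|\pi z-\pi z'|$ both differ from $|t(z)-t(z')|$ by at most $r_k/100$. Thus $t$ orders $Y_{k+1}\cap B(y,Rr_k)$. Betweenness in this order is determined by distances, so it does not depend on $y$ or on the line. In $B(y,5Ar_k)$, the edges of level $j\in\{k,k+1\}$ are exactly the pairs of consecutive points of $Y_j$ at distance at most $Ar_j$. So a point of $Y_j\cap B(y,4Ar_k)$ has either an edge or a free end on each of its two sides.

The \emph{refinement} of a flat edge $\{x,y\}$ of level $k$ is the ordered list $x=z_0,\dots,z_n=y$ of the points of $Y_{k+1}$ from $x$ to $y$. Note that $n\lesssim1$. With $u_i=\pi z_i-\pi z_{i-1}$, define
\[
\exc(x,y)=\Big(\sum_iU(u_i)-U\Big(\sum_iu_i\Big)\Big)_+.
\]
The vectors $u_i$ are nearly parallel, and $|u_i|\approx r_k$.

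\begin{proposition}\label{p:construct}
For any sequence of nets,
\[
\ell(E)\lesssim1+\sum_{k\ge0}r_kN_k+\sum_{k\ge0}\ \sum_{\text{flat edges of level }k}\exc(x,y).
\]
\end{proposition}

\begin{proof}
Give an edge $\{x,y\}$ the weight $U(\pi x-\pi y)$, and give a free end of level $k$ the weight $8\Lambda r_k$. The latter is a version of the phantom length of \cite{BS}, which goes back to \cite{Jones}. Let $\mathcal W_k$ be the total weight of level $k$. We claim that
\begin{equation}\label{e:pot}
\mathcal W_{k+1}+r_kT_k\le\mathcal W_k+Cr_kN_k+\sum_{\text{flat edges of level }k}\exc(x,y).
\end{equation}

By doubling, the edges and free ends of level $k+1$ that come within $3Ar_k$ of a non-flat point of $Y_k$ have total weight $\lesssim r_kN_k$. Consider any other edge or free end of level $k+1$, say on the right side of a point $z$. We use the order given by a point of $Y_k$ within $2r_k$ of $z$. Let $x$ be the last point of $Y_k$ at or before $z$, and let $y$ be the first one after $z$; one of them may not exist.

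If $\{x,y\}$ is an edge of level $k$, it is flat, and we charge our item to it. A step $\{z_{i-1},z_i\}$ of its refinement is either an edge of weight $U(u_i)$, or has length greater than $Ar_{k+1}$ and produces two free ends. In the second case these weigh $8\Lambda r_k\le|u_i|\le U(u_i)$ together. So the total charge to $\{x,y\}$ is at most its weight plus $\exc(x,y)$.

Otherwise $x$ has a free end on its right and $y$ has one on its left, and $z$ is within $2r_k$ of $x$ or of $y$. We charge our item to the corresponding free end. If the item is an edge, its other endpoint is within $2r_k$ of the same point, since otherwise $d(x,y)\le Ar_{k+1}+4r_k\le Ar_k$. A free end at $x$ is therefore charged only for edges between consecutive points within $2r_k$ on one side of $x$, and for at most one free end. The edges weigh at most $3\Lambda r_k$ in total, and the free end weighs $4\Lambda r_k$. This leaves at least $r_k$ of the original weight unused. As at most $2N_k$ free ends belong to non-flat points, \eqref{e:pot} follows.

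Since $\mathcal W_0\lesssim1$, summing \eqref{e:pot} bounds $\sum r_kT_k$ by the right side of the proposition. It remains to show that $\ell(E)\lesssim\sum r_k(T_k+N_k)$.

Call an edge of level $k$ \emph{broken} if its endpoints are not joined by a path of level $k+1$. The graph of level 0 is connected, and every point of $Y_{k+1}$ is joined to $Y_k$ at level $k+1$. By induction, the edges of level $k$ and the broken edges of earlier levels form a connected graph on $Y_k$. For large $k$ we have $Y_k=E$ and there are no edges of level $k$. So the broken edges connect $E$, and traversing each of them twice along a geodesic gives a curve through $E$. Finally, a broken edge of level $k$ either has a non-flat endpoint or has a free end of level $k+1$ in its refinement. Hence there are $\lesssim N_k+T_{k+1}$ of them, each of length at most $Ar_k$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:strat}(2)]
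Take $U=|\cdot|$ and nested maximal $r_k$-separated sets $Y_k$. If $y\in Y_k$ is not flat, then $\beta(x,r)\ge\epsilon/4$ for all $x\in B(y,r_k/3)$ and $r\in[2Rr_k,4Rr_k]$. So $\sum r_kN_k\lesssim\cI(\mathbf 1_{\{\beta>\epsilon_0\}})$ with $\epsilon_0=\epsilon/8$.

For a flat edge $\{x,y\}$ of level $k$, let $\nu$ be a unit direction of an optimal line for $\alpha=\alpha(x,Rr_k)$. The components of the $u_i$ orthogonal to $\nu$ have size at most $2\alpha Rr_k\le r_k/100$. As the $u_i$ are nearly parallel, we can choose the sign of $\nu$ so that $|u_i|\le\langle u_i,\nu\rangle+C\alpha^2r_k$ for all $i$. Thus $\exc(x,y)\lesssim\alpha^2r_k$, and we conclude by Proposition \ref{p:construct} and \eqref{e:disc1}.
\end{proof}

\subsection{Pinned $\beta$-numbers}

For $z\in E$, define $\beta^*(z,r)$ in the same way as $\beta(z,r)$, but using only horizontal lines through $z$. The gain $\rho^{1/s}$ in the next lemma is the key to the endpoint exponents.

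\begin{lemma}\label{l:pin}
Let $z\in E$.
\begin{enumerate}
\item $\beta^*(z,r)\lesssim\beta(z,r)^{1/s}$.
\item If $0<\rho\le1$ and $E\cap B(z,\rho r)$ contains $s+1$ points that are $\rho r/R$-separated, then
\[
\beta^*(z,r)\lesssim\rho^{-1}\beta(z,r)+\rho^{1/s}\beta^*(z,\rho r).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Let $r=1$, and let $L$ be an optimal line for $\beta=\beta(z,1)$, with unit direction $v$. Suppose $z=q\cdot g$ with $q\in L$ and $\|g\|\lesssim1$. Every point of $E\cap B(z,1)$ is within $\beta$ of some $q\cdot tv$ with $|t|\lesssim1$. Using the line $z\cdot\R v$ and \eqref{e:ident}, we get
\[
\beta^*(z,1)\le\beta+\sup_{|t|\lesssim1}\|\exp(-t\ad_v)g\|\lesssim\beta+\max_{j+k\le s}|\ad_v^kg_j|^{1/(j+k)}.
\]
For (1), take $q$ nearest to $z$, so that $|g|\lesssim\beta$. For (2), let $L'\ni z$ be optimal for $\beta^*(z,\rho)$, and put $\lambda=\beta/\rho+\beta^*(z,\rho)$. Lemma \ref{l:lines} at scale $\rho$ provides $q$ with $|\ad_v^kg_j|\lesssim\lambda^{j+k}\rho^j$. Then $\|g\|\lesssim\lambda\rho\le2$, and the maximum above is $\lesssim\lambda\rho^{1/s}$.
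\end{proof}

Let $m$ be a large integer, to be fixed shortly. Call $(x,k)$ \emph{linked} if there is a chain of points of $E$, with steps of length at most $r_{k+m}$, from $x$ to a point outside $B(x,r_k/4)$.

\begin{lemma}\label{l:link}
If the sets $X_k\subset E$ are $r_k/4$-separated, then
\[
\sum_{k\ge0}r_k\,\#\{x\in X_k:(x,k)\text{ is not linked}\}\lesssim2^m\ell(E).
\]
\end{lemma}

\begin{proof}
Divide $E$ into classes of points that are joined by chains with steps at most $r_{k+m}$. If $(x,k)$ is not linked, the class of $x$ lies in $B(x,r_k/4)$ and so contains boundedly many points of $X_k$. Order $E$ along a shortest curve through it, and let $d_i$ be the distances between successive points. The number of classes is at most $1+\#\{i:d_i>r_{k+m}\}$. Multiplying by $r_k$ and summing gives at most $2+2^{m+1}\sum d_i$.
\end{proof}

\begin{proposition}\label{p:nets}
Let $p>0$. For every $\eta>0$ there is a sequence of nets with
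\[
\sum_{k\ge0}\sum_{y\in Y_k}r_k\beta^*(y,Rr_k)^p\le C_\eta\,\cI(\beta^p)+\eta\,\ell(E),
\]
where $C_\eta$ does not depend on $E$.
\end{proposition}

\begin{proof}
Let $X_k$ be a maximal $r_k/4$-separated subset of $E$. For $z\in E$ and $x\in X_k$, put
\[
\Psi_k(z)=\sum_{j\ge k}r_j\beta^*(z,Rr_j)^p,\qquad\psi(x,k)=\min_{z\in E\cap B(x,r_k/2)}\Psi_k(z),
\]
and let $z(x,k)$ attain the minimum. Let $Y_k$ be a maximal $r_k$-separated subset of $Y_{k-1}\cup\{z(x,k):x\in X_k\}$ that contains $Y_{k-1}$, where $Y_{-1}=\emptyset$. This is a sequence of nets. Grouping terms by the level at which a point first appears, we see that the sum in the proposition is at most
\[
\Sigma:=\sum_{k\ge0}\sum_{x\in X_k}\psi(x,k).
\]
This is finite because $E$ is finite.

Suppose first that $(x,k)$ is linked, and write $\delta=r_{k+m}$. The chain contains $\gtrsim2^m$ points of $B(x,r_k/8)$ that are $\delta$-separated. They lie within $\delta/4$ of distinct points $x'\in X_{k+m}$. For each such $x'$, the point $z=z(x',k+m)$ lies in $B(x,r_k/2)$ and within $\delta$ of the chain. If $m$ is large, the chain leaves $B(z,R\delta)$, and so this ball contains $s+1$ points of $E$ that are $\delta$-separated. Lemma \ref{l:pin}(2) gives
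\[
\beta^*(z,Rr_{k+m-i})\le C_m\beta(x,2Rr_k)+C2^{-i/s}\beta^*(z,R\delta),\qquad1\le i\le m.
\]
Let $\theta=\min\{p/s,1/2\}$. Take $p$th powers, multiply by $r_{k+m-i}=2^i\delta$, and sum over $i$. This gives
\[
\psi(x,k)\le\Psi_k(z)\le C_mr_k\beta(x,2Rr_k)^p+C2^{m(1-\theta)}\psi(x',k+m),
\]
where $C$ does not depend on $m$. Averaging over the $\gtrsim2^m$ choices of $x'$, we obtain
\begin{equation}\label{e:linked}
\psi(x,k)\le C_mr_k\beta(x,2Rr_k)^p+C2^{-m\theta}\sum_{x'\in X_{k+m}\cap B(x,r_k)}\psi(x',k+m).
\end{equation}
Each $x'$ lies in boundedly many of the balls $B(x,r_k)$ with $x\in X_k$. We now fix $m$ so large that the last terms of \eqref{e:linked}, summed over all $(x,k)$, are at most $\Sigma/2$.

Suppose next that $(x,k)$ is not linked, and let $\eta'>0$. By Lemma \ref{l:pin}(1), we have $(\beta^*)^p\le\eta'+C_{\eta'}\beta^p$. Use this for the terms of $\Psi_k(x)$ with $r_j>\eta'r_k$, and use $\beta^*\le1$ for the others. This gives
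\begin{equation}\label{e:unlinked}
\psi(x,k)\le\Psi_k(x)\le4\eta'r_k+C_{\eta'}r_k\beta(x,Rr_k)^p.
\end{equation}
Summing \eqref{e:linked} and \eqref{e:unlinked} with the help of \eqref{e:disc1} and Lemma \ref{l:link}, we get
\[
\Sigma\le\tfrac12\Sigma+C_{\eta'}\cI(\beta^p)+C2^m\eta'\ell(E).
\]
The proposition follows by choosing $\eta'$ small.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:main}(2)]
By Proposition \ref{p:gauge}, it remains to prove the length bound when $G$ is $p$-smooth. Let $U$ satisfy \eqref{e:smooth}. Since $\delta_{-1}$ is an isometry, we may replace $U$ by $(U(u)+U(-u))/2$ and assume that it is even. Take the nets of Proposition \ref{p:nets}, keeping the value of $m$ fixed there.

Let $\{x,y\}$ be a flat edge of level $k$, with refinement $z_0,\dots,z_n$. Suppose that for some unit $v$ and some $\lambda$ we can write
\begin{equation}\label{e:steps}
u_i=t_iv+w_i,\qquad|\ad_v^jw_i|\lesssim\lambda^{j+1}r_k\quad\text{for all }i\text{ and all }j\ge0.
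\end{equation}
We claim that $\exc(x,y)\lesssim\lambda^pr_k$. As $\exc(x,y)\lesssim r_k$, we may assume that $\lambda$ is small. Then $|t_i|\approx r_k$ and the $t_i$ have the same sign, say positive. By Lemma \ref{l:angle}, each $u_i$ and each partial sum $u_1+\dots+u_i$ makes an angle $\lesssim\lambda$ with $v$. The claim follows from $n-1$ applications of \eqref{e:smooth}.

If $(x,k)$ is linked, then $E\cap B(x,r_k)$ contains $s+1$ points that are $r_{k+m}$-separated. They belong to all the balls $B(z_i,Rr_{k+1})$. Let $L_i\ni z_i$ be optimal for $\beta^*(z_i,Rr_{k+1})$, and apply Lemma \ref{l:lines} to $L_0$, $L_i$ and $z_i$. The case $j=1$ of its conclusion gives \eqref{e:steps}, with $v$ the direction of $L_0$ and
\[
\lambda=\max_i\beta^*(z_i,Rr_{k+1}).
\]

If $(x,k)$ is not linked, let $v$ be the direction of an optimal line for $\beta(x,Rr_k)$. Then $u_i=t_iv+w_i$ with $|w_i|\lesssim\beta(x,Rr_k)r_k$. So \eqref{e:steps} holds with $\lambda=\beta(x,Rr_k)^{1/s}$, and $\lambda^p\le\eta+C_\eta\beta(x,Rr_k)^p$.

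Each point of $Y_{k+1}$ belongs to boundedly many refinements. Proposition \ref{p:nets}, Lemma \ref{l:link} and \eqref{e:disc1} therefore bound the total excess by $C_\eta\cI(\beta^p)+C\eta\,\ell(E)$. Also $\sum r_kN_k\lesssim\cI(\beta^p)$ by \eqref{e:disc1}. Proposition \ref{p:construct} now gives
\[
\ell(E)\le C_\eta\big(1+\cI(\beta^p)\big)+C\eta\,\ell(E),
\]
with $C$ independent of $\eta$. Since $\ell(E)<\infty$, taking $\eta=1/(2C)$ finishes the proof.
\end{proof}

\section{Proof of Proposition \ref{p:compute} and Corollary \ref{c:sharp}}\label{s:compute}

\begin{proof}[Proof of Proposition \ref{p:compute}]
We first show, for any $k$, that a solution $V$ of \eqref{e:hess} makes $G$ $2k$-smooth. As $\angle\le2$, this also gives the ``if'' part of (3). The gauge $U=2V-|\cdot|$ satisfies $D^2U(v)[w,w]\le-1$ for orthonormal $v,w$ with $\ad_v^{k-1}w=0$. By compactness there are $c,C>0$ with
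\[
D^2U(v)[w,w]\le C|\ad_v^{k-1}w|^2-c|w|^2,\qquad|v|=1,\ w\perp v.
\]
Taylor's theorem then gives, for small $w\perp v$,
\[
U(v+w)\le U(v)+DU(v)w+C|\ad_v^{k-1}w|^2.
\]
It is enough to check \eqref{e:smooth} when $\angle(u,u')$ is small. Let $v$ be the unit direction of $u+u'$, and write $u=t(v+w)$ and $u'=t'(v+w')$ with $w,w'\perp v$. Then $tw+t'w'=0$, so the first order terms cancel:
\[
U(u)+U(u')-U(u+u')\le Ct|\ad_v^{k-1}w|^2+Ct'|\ad_v^{k-1}w'|^2.
\]
By Lemma \ref{l:angle}(2) and (3), the right side is $\lesssim(|u|+|u'|)\angle(u,u')^{2k}$.

For (1), use a partition of unity on the sphere to build a smooth gauge $V$ that equals the linear function $2\langle\cdot,v\rangle$ near each of the exceptional vectors $v$. Then \eqref{e:hess} holds at those vectors. At any other $v$ it concerns only $w\in\R v$, and so it holds by homogeneity.

For (2), let $U$ satisfy \eqref{e:smooth}, and let $\mu\ge1$ be its infimum over the unit sphere of $P$. Given a small $\theta>0$, choose a unit $v\in P$ with $U(v)\le\mu+\theta^3$, and a unit $w\in P$ as in the hypothesis. Lemma \ref{l:angle}(1) gives $\angle(v,v\pm\theta w)\lesssim\theta^{1/k}$. Hence
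\[
\theta^2\lesssim2\mu\sqrt{1+\theta^2}-2\mu-2\theta^3\le U(v+\theta w)+U(v-\theta w)-U(2v)\lesssim\theta^{p/k}.
\]
Letting $\theta\to0$ gives $p\le2k$.

It remains to prove the ``only if'' part of (3). For $k=1$ the condition is empty, so let $k\ge2$. If $U$ satisfies \eqref{e:smooth}, then so does its lower semicontinuous envelope. We may thus assume that $U$ is Borel. Let $U_\delta(u)$ be the average of $U(Ou)$ over rotations $O$ of $V_1$, against a standard smooth probability density supported within $\delta$ of the identity. This is a gauge, smooth away from 0, with $|D^4U_\delta|\lesssim\delta^{-4}$ near the unit sphere.

Let $v,w$ be orthonormal with $\ad_v^{k-1}w=0$. For $O$ in the support, $|\ad_{Ov}^jOw|$ is $\lesssim1$ for all $j$, is $\lesssim\delta$ for $j\ge k-1$, and vanishes for $j\ge e$. By Lemma \ref{l:angle}(1),
\[
\angle\big(O(v+\theta w),O(v-\theta w)\big)\lesssim\theta^{1/(k-1)}+(\delta\theta)^{1/e}.
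\]
Averaging \eqref{e:smooth} and using Taylor's theorem, we get
\[
\theta^2D^2U_\delta(v)[w,w]\le C\big(\theta^{p/(k-1)}+(\delta\theta)^{p/e}+\theta^4\delta^{-4}\big).
\]
Since $p>4e/3$, we can take $\delta=\theta^a$ with $\max\{0,2e/p-1\}<a<1/2$. As also $p>2(k-1)$, the right side is $o(\theta^2)$. So for small $\theta$ we have $D^2U_\delta(v)[w,w]\le1/2$ for all such $v,w$. Then $V=2U_\delta-|\cdot|$ satisfies \eqref{e:hess}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:sharp}]
By Theorem \ref{th:main} and Proposition \ref{p:compute}(2) with $P=V_1$, no $p>2e$ is sufficient and no $p<2e$ is necessary. The first two assertions now follow from Proposition \ref{p:compute}(3) with $p=2e$.

In rank two, let $v^\perp$ be the rotation of $v$ by a right angle. Then $v\mapsto\ad_v^{e-1}v^\perp$ is a nonzero homogeneous polynomial map on the plane, so it has finitely many zeros on the circle. In a free Carnot group, $e=s$ and $\ad_v^{s-1}w\ne0$ whenever $v,w$ are independent. In both cases Proposition \ref{p:compute}(1) applies with $k=e$. The Heisenberg group $\H$ has $e=2$, and the Engel group has $e=3$.

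If two independent horizontal vectors commute, parts (1) and (2) of the proposition with $k=1$ show that the sufficient exponents are exactly $(0,2]$. If not, part (1) with $k=2$ shows that 4 is sufficient. This settles step two, where $e=2$. If $s\le3$, then no $p>6$ is sufficient and $4e/3\le4$. So by part (3), either every $p\in(4,6]$ is sufficient or none is.
\end{proof}

We end with a group in which $e<s$. In the free Lie algebra of step 5 on two generators $X,Y$, the top layer has dimension 6. Each $\ad_v^4w$ with $v,w\in V_1$ is a multiple of $\ad_v^3[X,Y]$, which is a cubic in the two coordinates of $v$. These vectors thus span a central subspace of dimension at most 4. The quotient by this subspace has $s=5$ and $e=4$. Theorem \ref{th:li} gives the necessary exponent 10 for this group, whereas by Corollary \ref{c:sharp} the exponent 8 is both necessary and sufficient.

\end{document}
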